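# The algebraic structure of countably compact Abelian groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that an Abelian group of any size admits a countably compact group topology whenever its cardinal invariants satisfy two natural conditions. The topology has no non-trivial convergent sequences, and all its finite powers are countably compact. This classifies in ZFC the Abelian groups of size at most $\mathfrak c$ that admit a countably compact group topology, and it covers every torsion-free Abelian group with $|G|^\omega=|G|$. We also prove new necessary conditions in ZFC. Assuming $V=L$, we obtain a complete classification, with no restriction on cardinality.

## 1. Introduction

All topologies are Hausdorff, and all groups are Abelian unless stated otherwise. We write $r(G)$ for the torsion-free rank of $G$. For positive integers $m,n$ put
$$G[n]=\{g:ng=0\},\qquad mG[n]=m(G[n]),\qquad |G|_d=\min_{n\ge1}|nG|.$$
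The group $G$ is *bounded* if $|G|_d=1$.

García-Ferreira and Tomita asked whether an Abelian group with a pseudocompact group topology also has a strongly pseudocompact one. Dorantes-Aldama and Shakhmatov [9] proved this for torsion and torsion-free groups under the Singular Cardinals Hypothesis (SCH). Strong pseudocompactness is a weakening of countable compactness, and behind their question lies an older problem: *which Abelian groups admit a countably compact group topology?* The corresponding problem for pseudocompactness has recently been solved [5].

### Previous results

The following results use additional set-theoretic assumptions.

- Under CH, Tkachenko [16] constructed a countably compact group topology on $\mathbb Z^{(\mathfrak c)}$.
- Dikranjan and Tkachenko [8] classified the groups of size $\mathfrak c$ under Martin's Axiom. For non-torsion groups, $\mathfrak c$ incomparable selective ultrafilters suffice [1].
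- Dikranjan and Shakhmatov [7] classified the groups of size at most $2^{\mathfrak c}$ in a forcing model.
- Castro-Pereira and Tomita [4] treated torsion groups of all sizes, using cardinal arithmetic assumptions and a selective ultrafilter.
- Bellini, Hart, Rodrigues and Tomita [2] treated free Abelian groups of size $\kappa=\kappa^\omega$, using $\mathfrak c$ incomparable selective ultrafilters.

In ZFC, Hrušák, van Mill, Ramos-García and Shelah [12] constructed an infinite countably compact Boolean group without non-trivial convergent sequences. Trianon Fraga and Rodrigues [18] recently obtained such a topology on every torsion-free group of size $\mathfrak c$. The ZFC classification of all groups of size $\mathfrak c$ is Problem 6.3 of [3].

### New results

Call a group topology *good* if all its finite powers are countably compact and every convergent sequence is eventually constant.

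**Theorem A (ZFC).** *An Abelian group $G$ admits a good topology if it satisfies both of the following conditions.*

- **(A1)** *Every infinite cardinal of the form $\kappa=|mG[n]|$ satisfies $\kappa^\omega=\kappa$.*
- **(A2)** *Either $G$ is bounded or $r(G)=(|G|_d)^\omega$.*

**Theorem B (ZFC).**

1. *Suppose $\operatorname{cf}\kappa=\omega$ and $\lambda^{\mathfrak c}<\kappa$ for all $\lambda<\kappa$. Then no countably compact group, Abelian or not, has cardinality $\kappa$.*
2. *Every unbounded countably compact Abelian group satisfies $|G|_d\le r(G)^{\mathfrak c}$.*
3. *If $G$ is as in (2) and $r(G)$ is a singular strong limit cardinal, then $|G|_d=r(G)$.*

**Theorem C.** *Assume $V=L$. For every Abelian group $G$ the following are equivalent.*

- **(a)** *$G$ admits a countably compact group topology.*
- **(b)** *$G$ admits a good topology.*
- **(c)** *Each $|mG[n]|$ is finite or has uncountable cofinality, and one of the following holds:*
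  - *$G$ is bounded;*
  - *$r(G)=|G|_d$, and this cardinal has uncountable cofinality;*
  - *$r(G)=\aleph_1$ and $|G|_d=\aleph_2$.*

*GCH alone suffices, except for the implication (c)$\Rightarrow$(b) in the last of the three cases.*

**Corollary D.**

1. *(ZFC) A group $G$ of size at most $\mathfrak c$ admits a countably compact group topology if and only if each $mG[n]$ is finite or of size $\mathfrak c$, and $G$ is bounded or has $r(G)=\mathfrak c$. It then admits a good topology.*
2. *(ZFC) Every torsion-free group and every Boolean group with $|G|^\omega=|G|$ admits a good topology. In particular, there are arbitrarily large countably compact free Abelian groups without non-trivial convergent sequences.*
3. *(SCH) A torsion-free group of size at least $2^{\mathfrak c}$ admits a countably compact group topology if and only if $\operatorname{cf}|G|>\omega$.*
4. *The statement "every torsion or torsion-free group that admits a pseudocompact group topology admits a countably compact one" follows from GCH, and is independent of ZFC.*

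Theorem B(1) bears on van Douwen's question [10] whether the cardinality of an infinite countably compact group must have uncountable cofinality. Tomita [17] gave a consistent counterexample. Theorem B(1) shows that under SCH there is no counterexample larger than $2^{\mathfrak c}$.

We do not claim a ZFC classification of all groups, and we do not know whether Theorem C follows in full from GCH.

### Method and conventions

We follow the established scheme of assigning independent elements as ultrafilter limits and extending characters from countable subgroups; see [2, 12, 18]. There are two main new ingredients. Section 2 shows that, up to subsequences, the sequences in a group of any size fall into only $\mathfrak c$ well-behaved subgroups. Section 3 uses equidistribution to find one ultrafilter for each of these subgroups.

We use the following standard facts; see [6, 10].

- Countably compact groups are pseudocompact, precompact and Baire. So if such a group is a countable union of closed subgroups, one of them has finite index.
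- An infinite pseudocompact group has size at least $\mathfrak c$. Under GCH its size has uncountable cofinality.
- A pseudocompact Abelian group is bounded or has torsion-free rank at least $\mathfrak c$.

From algebra [11] we use the theory of divisible groups. We also use that bounded groups, and subgroups of direct sums of cyclic groups, are direct sums of cyclic groups.

The circle group $\mathbb T$ is multiplicative, and $\widehat H$ is the compact dual of the discrete group $H$. Homomorphisms act on sequences termwise. "Almost all" means all but finitely many. For infinite $X\subseteq\omega$, we write $u|X$ for the subsequence of $u$ along $X$, reindexed by $\omega$.

## 2. A covering theorem for sequences

A sequence is *bounded-to-one* if, for some $d<\omega$, it takes no value more than $d$ times. A subgroup of $G^\omega$ is *spread* if all its non-zero members are bounded-to-one. Let $C(G)$ be the group of eventually constant sequences in $G$.

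**Theorem 2.1.** *For every group $G$ there is a family $\mathcal S(G)$ of at most $\mathfrak c$ spread subgroups of $G^\omega$, each a direct sum of cyclic groups, with the following property. For every finite $U\subseteq G^\omega$ there are an infinite $X\subseteq\omega$ and $M\in\mathcal S(G)$ such that $u|X\in C(G)+M$ for all $u\in U$.*

Put $R=\mathbb Q\oplus\mathbb Q/\mathbb Z$. Embed $G$ in $D=R^{(I)}$, where $I$ is an ordinal, and identify $D$ with the constant sequences in $D^\omega$.

Call a pair $(Y,E)$ *decisive* if $Y\subseteq\omega$ is infinite, $D\le E\le D^\omega$, and every $u\in E$ is either zero at almost all points of $Y$ or non-zero at almost all points of $Y$.

**Lemma 2.2.** *There is a family $\mathcal E$ of at most $\mathfrak c$ decisive pairs such that, for every countable $U\subseteq D^\omega$ and every infinite $X\subseteq\omega$, some $(Y,E)\in\mathcal E$ has $Y\subseteq X$ and $U\subseteq E$.*

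*Proof.* For each decisive $(Y,E)$, use Zorn's lemma to fix a maximal group $E_Y^*\supseteq E$ such that $(Y,E_Y^*)$ is decisive. By maximality, $E_Y^*$ contains every sequence that vanishes on $Y$.

Let $\mathcal E$ be the closure of $\{(\omega,D)\}$ under these operations:

- passing from $(Y,E)$ to $(Y',E)$, where $Y'$ is infinite and $Y'\setminus Y$ is finite;
- passing from $(Y,E)$ to $(Y,E_Y^*)$;
- passing from pairs $(Y,E_n)$ with $E_0\le E_1\le\cdots$ to $(Y,\bigcup_nE_n)$.

The operations preserve decisiveness. The closure is reached in $\omega_1$ steps and has size at most $\mathfrak c$.

Let $(Y,E)\in\mathcal E$ with $E$ maximal, and let $u\notin E$. Then some $mu+e$, with $m\in\mathbb Z$ and $e\in E$, has infinitely many zero terms and infinitely many non-zero terms on $Y$. Hence $mu\notin E$. If $Y'\subseteq Y$ is the set where $mu+e$ vanishes, then $mu\in E_{Y'}^*$. So passing to $(Y',E_{Y'}^*)$ strictly enlarges the ideal $\{m\in\mathbb Z:mu\in E\}$. Since $\mathbb Z$ is Noetherian, finitely many such steps lead to a pair whose group contains $u$.

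Start from $(X,D)$ and absorb the members of $U$ one at a time. We get pairs $(Y_n,E_n)\in\mathcal E$ with $Y_n$ decreasing and $E_n$ increasing. Take an infinite $Y\subseteq X$ almost contained in every $Y_n$. Then $(Y,\bigcup_nE_n)$ is as required. ∎

**Lemma 2.3.** *There is a family of at most $\mathfrak c$ pairs $(B,\mathcal Y)$, where $D^{(\omega)}\le B\le D^\omega$ and $\mathcal Y$ is a countable family of infinite subsets of $\omega$, such that:*

- *(a) if $u\in B\setminus D^{(\omega)}$, then for some $Y\in\mathcal Y$ we have $u_k\ne0$ for almost all $k\in Y$;*
- *(b) every countable subset of $D^\omega$ is contained in one of the groups $B$.*

*Proof.* Since $D^{(\omega)}$ is divisible, there is a homomorphic retraction $\rho:D^\omega\to D^{(\omega)}$. Write $1_Yu$ for the sequence equal to $u$ on $Y$ and to zero elsewhere.

Consider pairs $(Y_t,E_t)\in\mathcal E$ for $t<\omega$, and finite sets $F_{j,t}\subseteq\omega$ increasing in $j<\omega$, such that
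$$\bigcup_t(Y_t\setminus F_{j,t})\ \text{ is cofinite for every }j.\tag{2.1}$$
There are at most $\mathfrak c$ such systems. For each of them define the group
$$B_0=\Big\{u\in\bigcap_tE_t:\ \exists j\ \forall t\ \ \rho(1_{Y_t}u)\text{ vanishes outside }F_{j,t}\Big\}.$$
Put $B=B_0+D^{(\omega)}$ and $\mathcal Y=\{Y_t:t<\omega\}$.

It suffices to check (a) for $u\in B_0$, with witness $j$. If the conclusion of (a) fails, decisiveness gives $1_{Y_t}u\in D^{(\omega)}$ for every $t$. Then $\rho$ fixes $1_{Y_t}u$, so $u$ vanishes on $Y_t\setminus F_{j,t}$. By (2.1), $u\in D^{(\omega)}$.

For (b), let $U=\{u^i:i<\omega\}$. Let $F_j(Y)$ be the finite set of indices at which some $\rho(1_Yu^i)$ with $i\le j$ is non-zero. Fix $j$, and consider the sets $Y\setminus F_j(Y)$ for all $(Y,E)\in\mathcal E$ with $U\subseteq E$. Their union meets every infinite set by Lemma 2.2, so it is cofinite. Countably many of these pairs $(Y_t,E_t)$ suffice to give the same unions for all $j$. With $F_{j,t}=F_j(Y_t)$ we obtain (2.1) and $U\subseteq B_0$. ∎

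**Lemma 2.4.** *There is a family of at most $\mathfrak c$ pairs $(K,X)$, where $K\le D^\omega$ and $X\subseteq\omega$ is infinite, such that:*

- *(a) for every $u\in K$ there is $d<\omega$ such that $u|X$ takes only finitely many values more than $d$ times;*
- *(b) for every finite $U\subseteq D^\omega$ there is an infinite $X_0\subseteq\omega$ such that $\{u|X_0:u\in U\}$ is contained in one of the groups $K$.*

*Proof.* The *columns* of $u\in D^\omega$ are the sequences $(u_n(i))_{n<\omega}\in R^\omega$, for $i\in I$. Let $Z$ be the group of sequences all of whose columns are eventually zero. It is divisible, since zero entries can be kept zero when dividing, and $D\cap Z=0$. So $D\oplus Z$ is a direct summand of $D^\omega$. Fix homomorphisms $c:D^\omega\to D$ and $z:D^\omega\to Z$ such that
$$u=c(u)+z(u)\qquad\text{for }u\in D\oplus Z.$$
For $X\subseteq\omega$ put
$$\operatorname{mult}_X(u)=\sup_{i\in I}|\{n\in X:u_n(i)\ne0\}|.$$
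This quantity is subadditive in $u$.

Let $\Gamma=\{\gamma\le I:\operatorname{cf}\gamma=\omega\}$. For each $\gamma\in\Gamma$ fix $0=\gamma_0<\gamma_1<\cdots$ with supremum $\gamma$. Let $P_{\gamma,k}:D\to D$ be the projection onto the coordinates in $[\gamma_k,\gamma_{k+1})$. Define a homomorphism $c_\gamma:D^\omega\to D^\omega$ by
$$c_\gamma(u)=\big(c(P_{\gamma,k}u)\big)_{k<\omega}.$$

*Definition of the pairs.* Consider the following data, of which there are at most $\mathfrak c$ choices:

- a countable group $\Lambda\le R^\omega$ whose members are each eventually constant or eventually injective;
- a pair $(B,\mathcal Y)$ from Lemma 2.3;
- a function $h:\omega\to\omega$ with $h(n)\ge n$;
- an infinite $X\subseteq\omega$ such that each $Y\in\mathcal Y$ meets $[h(n),n^+]$ for almost all $n\in X$, where $n^+$ is the next element of $X$ after $n$.

Let $K$ consist of the sequences $u$ that satisfy (1) and (2) below, and satisfy (3)–(5) for every $\gamma\in\Gamma$.

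1. All columns of $u$ lie in $\Lambda$.
2. $\operatorname{mult}_X(z(u))<\infty$.
3. $c_\gamma(u)\in B$.
4. For almost all $n$, we have $P_{\gamma,k}u_n=0$ for all $k\ge h(n)$.
5. $\limsup_{k\to\infty}\operatorname{mult}_{X\cap[k,\omega)}\big(z(P_{\gamma,k}u)\big)<\infty$.

Each condition defines a subgroup, so $K$ is a group.

*Proof of (a).* Let $u\in K$. If some column is eventually injective, then so is $u$, and we are done. Otherwise all columns are eventually constant. Let $x\in R^I$ be the vector of their eventual values.

Suppose $x$ has finite support. Then $u=x+z(u)$. So on $X$ each value other than $x$ is taken at most $\operatorname{mult}_X(z(u))$ times.

Suppose $x$ has infinite support. Let $\gamma\in\Gamma$ be the supremum of the first $\omega$ points of this support. Each restriction $x^k$ of $x$ to $[\gamma_k,\gamma_{k+1})$ belongs to $D$, and infinitely many $x^k$ are non-zero. Since $P_{\gamma,k}u-x^k\in Z$, we have
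$$c_\gamma(u)=(x^k)_{k<\omega},\qquad z(P_{\gamma,k}u)=P_{\gamma,k}u-x^k.$$
By (3), there is $Y\in\mathcal Y$ such that $x^k\ne0$ for almost all $k\in Y$. Let $d$ be the upper limit in (5).

For sufficiently large $n\in X$, choose $k\in Y\cap[h(n),n^+]$. Since $k\ge n$ is large, $x^k\ne0$ and the multiplicity in (5) is at most $d$. Also $P_{\gamma,k}u_n=0$ by (4). If $m\in X$, $m>n$ and $u_m=u_n$, then $m\ge k$ and
$$z(P_{\gamma,k}u)_m=-x^k\ne0.$$
There are at most $d$ such $m$. Thus every value whose first occurrence in $X$ is late enough occurs at most $d+1$ times on $X$.

*Proof of (b).* The members of $U$ have only countably many distinct columns, which generate a countable group. By diagonalization, pass to a common subsequence on which every member of this group is eventually constant or eventually injective. Rename the resulting set $U$, and let $\Lambda$ be the group generated by its columns. This gives (1).

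Let $J\subseteq I$ be the countable union of the supports of all terms of members of $U$. The set $\Gamma_0=\{\gamma\in\Gamma:\sup(J\cap\gamma)=\gamma\}$ is countable. If $\gamma\in\Gamma\setminus\Gamma_0$ and $u\in U$, then $P_{\gamma,k}u=0$ for almost all $k$. So (3)–(5) hold at such $\gamma$ for any choice of the remaining data.

Use Lemma 2.3(b) to choose $(B,\mathcal Y)$ so that (3) holds for all $u\in U$ and $\gamma\in\Gamma_0$. Each $u_n$ has finite support, so we can secure (4) by choosing $h$ to eventually dominate countably many functions.

Finally, enumerate $\Gamma_0$ and $\mathcal Y$, and choose $X=\{n_0<n_1<\cdots\}$ recursively. Given $n_0,\dots,n_j$, let $V_j\subseteq Z$ be the finite set of all $z(u)$ and $z(P_{\gamma,k}u)$, where $u\in U$, $k\le n_j$, and $\gamma$ is among the first $j$ members of $\Gamma_0$. Choose $n_{j+1}>n_j$ so large that:

- each of the first $j$ members of $\mathcal Y$ meets $[h(n_j),n_{j+1}]$;
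- for each $w\in V_j$, the support of $w_{n_{j+1}}$ is disjoint from the supports of $w_{n_0},\dots,w_{n_j}$.

The second requirement can be met because $V_j\subseteq Z$. The multiplicity in (2) is now at most $1$. For each $\gamma\in\Gamma_0$, so is the multiplicity in (5) for all large $k$. Hence $U\subseteq K$. ∎

*Proof of Theorem 2.1.* For $(K,X)$ from Lemma 2.4 and $(Y,E)\in\mathcal E$ with $Y\subseteq X$, put
$$L=C(G)+\big(G^\omega\cap\{u|Y:u\in K\cap E\}\big).$$
There are at most $\mathfrak c$ such groups. By Lemmas 2.4(b) and 2.2, every finite subset of $G^\omega$ lies in one of them after passing to a common subsequence.

Let $u\in K\cap E$. Since $E$ contains the constants, decisiveness shows that $u|Y$ is eventually constant or finite-to-one. In the second case it is bounded-to-one by Lemma 2.4(a). So all members of $L\setminus C(G)$ are bounded-to-one.

The group $R$ is the union of an increasing sequence of finitely generated subgroups. Embedding $L/C(G)$ in a direct sum of copies of $R$, we can therefore write $L$ as an increasing union of groups $L_j\supseteq C(G)$, $j<\omega$, with each $L_j/C(G)$ a direct sum of cyclic groups.

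Each generator lifts to a sequence of the same order. Indeed, suppose $qb$ is constant from the index $n_0$ on. Subtract the constant $b_{n_0}$ from $b$ and replace the first $n_0$ terms by zero. The result lies in $b+C(G)$ and is annihilated by $q$.

Hence $L_j=C(G)\oplus M_j$, where $M_j$ is spread and is a direct sum of cyclic groups. Let $\mathcal S(G)$ consist of all these groups $M_j$. ∎

## 3. Ultrafilters from equidistribution

Fix a free ultrafilter $\mathcal U$ on $\omega$. For bounded $f:\omega\to\mathbb C$ define the mean
$$\mathbf m(f)=\lim_{N\to\mathcal U}\frac1{N^2}\sum_{n<N^2}f(n).$$
Let $H$ be a countably infinite group. Call a subset of $\widehat H$ *positive* if it is Borel and has positive Haar measure.

If $u\in H^\omega$ takes no value more than $d$ times, orthogonality of characters gives
$$\int_{\widehat H}\Big|\frac1{N^2}\sum_{n<N^2}\theta(u_n)\Big|^2d\theta\le\frac d{N^2}.$$
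These bounds are summable. So, as in Weyl's classical argument,
$$\frac1{N^2}\sum_{n<N^2}\theta(u_n)\longrightarrow0\quad\text{for Haar-almost every }\theta.\tag{3.1}$$

We use Mycielski's theorem [15] in the following form. If $O$ is an atomless standard probability space and $A\subseteq O^2$ has full measure, then there is $P\subseteq O$ of size $\mathfrak c$ such that $(x,y)\in A$ for all distinct $x,y\in P$.

**Lemma 3.1.** *Let $U$ be a countable set of bounded-to-one sequences in $H$, let $O\subseteq\widehat H$ be positive, and let $\Phi$ be a set of fewer than $\mathfrak c$ bounded functions on $\omega$. Then some $\theta\in O$ satisfies $\mathbf m(f\cdot\theta(u))=0$ for all $f\in\Phi$ and $u\in U$.*

*Proof.* If $\theta$ and $\theta'$ are independent and Haar distributed, then $\theta\overline{\theta'}$ is Haar distributed. By (3.1) and Mycielski's theorem, there is $P\subseteq O$ of size $\mathfrak c$ such that
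$$\mathbf m\big(\theta(u)\overline{\theta'(u)}\big)=0$$
for all $u\in U$ and all distinct $\theta,\theta'\in P$.

For fixed $u$, the functions $\theta(u)$, $\theta\in P$, are thus orthonormal for the semi-inner product $\mathbf m(f\bar g)$. By Bessel's inequality, each pair $(f,u)$ excludes only countably many $\theta\in P$. Fewer than $\mathfrak c$ are excluded in total. ∎

Fix an enumeration $\mathbb T^\omega=\{f_\xi:\xi<\mathfrak c\}$.

**Lemma 3.2.** *For each $\xi<\mathfrak c$, let $H_\xi$ be a countably infinite group, $O_\xi\subseteq\widehat{H_\xi}$ a positive set, and $\mathcal M_\xi$ a countable family of countable spread subgroups of $H_\xi^\omega$. Then there are $\theta_\xi\in O_\xi$, with $\mathbf m(\theta_\xi(u))=0$ for all non-zero $u\in\bigcup\mathcal M_\xi$, such that the following holds for every $\beta<\mathfrak c$.*

*Let $\Phi_\beta\le\mathbb T^\omega$ be generated by all $f_\xi$ and $\theta_\xi(u)$ with $\xi<\beta$ and $u\in\bigcup\mathcal M_\xi$. There is $y_\beta\in\widehat{\Phi_\beta}$ such that, for every choice of $M_\xi\in\mathcal M_\xi$ and $\psi_\xi\in\widehat{M_\xi}$ for $\beta\le\xi<\mathfrak c$, some free ultrafilter $p$ on $\omega$ satisfies*
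$$\lim_pf=y_\beta(f)\quad(f\in\Phi_\beta),\qquad \lim_p\theta_\xi(u)=\psi_\xi(u)\quad(\xi\ge\beta,\ u\in M_\xi).$$

*Proof.* Since $|\Phi_\xi|<\mathfrak c$, Lemma 3.1 lets us choose $\theta_\xi\in O_\xi$ recursively so that
$$\mathbf m(f\cdot\theta_\xi(u))=0\qquad\Big(f\in\Phi_\xi,\ \ 0\ne u\in\bigcup\mathcal M_\xi\Big).\tag{3.2}$$

Fix $\beta$, and let $x_n\in\widehat{\Phi_\beta}$ be evaluation at $n$. The functional $F\mapsto\mathbf m((F(x_n))_n)$ on continuous functions defines a Radon probability measure $\nu$ on $\widehat{\Phi_\beta}$. Choose $y_\beta$ in its support.

Given the groups $M_\xi$, let $\Pi=\prod_{\xi\ge\beta}\widehat{M_\xi}$. Let $x_n'\in\Pi$ have $\xi$-th coordinate $u\mapsto\theta_\xi(u_n)$. The sequence $(x_n,x_n')$ defines in the same way a measure $\mu$ on $\widehat{\Phi_\beta}\times\Pi$, with first marginal $\nu$.

The integral against $\mu$ of a character that is non-trivial on $\Pi$ has the form
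$$\mathbf m\big(f\cdot\theta_{\xi_1}(u^1)\cdots\theta_{\xi_k}(u^k)\big),$$
where $f\in\Phi_\beta$, $\beta\le\xi_1<\dots<\xi_k$, and $u^k\ne0$. It vanishes by (3.2) for $\xi_k$. Comparing Fourier coefficients, we see that $\mu$ is the product of $\nu$ and Haar measure.

So the point $(y_\beta,(\psi_\xi)_\xi)$ lies in the support of $\mu$. Finite sets have mean zero, so each neighbourhood of this point contains $(x_n,x_n')$ for infinitely many $n$. The point is therefore the limit of $(x_n,x_n')$ along a free ultrafilter. ∎

Call a family $(p_t)_{t\in T}$ of free ultrafilters on $\omega$ *flexible* if it has the following property. Suppose we are given a countably infinite group $H$ and a countable $S\subseteq T$. Suppose that for each $t\in S$ we are given a countable spread group $M_t\le H^\omega$ and a homomorphism $\tau_t:M_t\to H$. Then every positive $O\subseteq\widehat H$ contains a character $\theta$ with
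$$\lim_{p_t}\theta(u)=\theta(\tau_tu)\qquad(t\in S,\ u\in M_t).$$

**Lemma 3.3.** *If $|T|\le2^{\mathfrak c}$, there is a flexible family indexed by $T$.*

*Proof.* There is a set $\mathcal G$ of at most $\mathfrak c$ maps $T\to\omega$ such that each countable subset of $T$ is mapped injectively by one of them. This is the Engelking–Karłowicz argument. Regard $T$ as a subset of $\{0,1\}^{\mathfrak c}$, and take the maps $t\mapsto g'(t{\restriction}J)$, where $J\subseteq\mathfrak c$ is countable and $g':\{0,1\}^J\to\omega$ has countable support.

A *task* is a tuple $(H,O,(M^k,\tau^k)_{k<\omega},g)$, where:

- $H$ is a group with underlying set $\omega$, and $O\subseteq\widehat H$ is positive;
- each $M^k\le H^\omega$ is countable and spread, and $\tau^k:M^k\to H$ is a homomorphism;
- $g\in\mathcal G$.

There are $\mathfrak c$ tasks. List them on an index set $\Omega_1\subseteq\mathfrak c$ of size $\mathfrak c$, each task appearing $\mathfrak c$ times. Apply Lemma 3.2 with the data $H_\xi$, $O_\xi$ and $\mathcal M_\xi=\{M_\xi^k:k<\omega\}$ for $\xi\in\Omega_1$. For now take $\Omega_1=\mathfrak c$; in Section 6 we shall put other data outside $\Omega_1$.

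For each $t\in T$, the lemma gives an ultrafilter $p_t$ such that, for all sufficiently large $\xi\in\Omega_1$,
$$\lim_{p_t}\theta_\xi(u)=\theta_\xi\big(\tau_\xi^{g_\xi(t)}u\big)\qquad\big(u\in M_\xi^{g_\xi(t)}\big).\tag{3.3}$$

Any family with this property is flexible. Indeed, given data as in the definition, we may assume that $H$ has underlying set $\omega$. Choose $g\in\mathcal G$ injective on $S$. Form the task with $(M^{g(t)},\tau^{g(t)})=(M_t,\tau_t)$ for $t\in S$, and with all other $M^k$ zero. This task is listed cofinally often, and $\operatorname{cf}\mathfrak c>\omega$. So it has an index $\xi$ at which (3.3) holds for all $t\in S$. Take $\theta=\theta_\xi$. ∎

## 4. Proof of Theorem A

Put $\kappa_\infty(G)=r(G)$. For a prime power $q=\ell^k$ with $k\ge1$, put $\kappa_q(G)=|\ell^{k-1}G[q]|$. We use the following observation.

**(∗)** *If $\kappa_q(G)$ is infinite and $H\le G$ has size less than $\kappa_q(G)$, then some $e\in G$ of order $q$ satisfies $\langle e\rangle\cap H=0$.*

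For $q=\infty$ this follows by comparing ranks. For $q=\ell^k$, choose $e\in G[q]$ with $\ell^{k-1}e\notin H$.

**Proposition 4.1.** *Let $G$ satisfy (A1) and (A2). Let $(p_t)_{t\in T}$ be flexible, where $|T|\le\kappa_q(G)$ whenever $\kappa_q(G)$ is infinite. For each $t\in T$, let $M_t\le G^\omega$ be spread and a direct sum of cyclic groups. Then $G$ has a group topology without non-trivial convergent sequences in which, for every $t$, each member of $M_t$ has a $p_t$-limit.*

*Proof.* We may assume that $G$ is infinite. Write $\kappa_q=\kappa_q(G)$. Choose a basis of each $M_t$ consisting of elements of infinite or prime power order. Let $\mathcal B$ be the set of pairs $s=(t,b)$ with $b$ in the basis of $M_t$, and write $p_s=p_t$ and $b^s=b$. Let $\mathcal B_q$ be the set of $s$ for which $b^s$ has order $q$.

*Step 1: if $\mathcal B_q\ne\emptyset$, then $\kappa_q$ is uncountable and $|\mathcal B_q|\le\kappa_q$.*

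Suppose $q=\ell^k$. For fixed $t$, the sequences $\ell^{k-1}b$ with $(t,b)\in\mathcal B_q$ are distinct and non-zero. They are therefore bounded-to-one, and their terms lie in $\ell^{k-1}G[q]$. So $\kappa_q$ is infinite, and by (A1) we have $|\mathcal B_q|\le|T|\cdot\kappa_q^\omega=\kappa_q$.

Suppose $q=\infty$. Then $G$ is unbounded. Choose $n$ with $|nG|=|G|_d$, and argue in the same way with the sequences $nb$ and (A2).

*Step 2: choosing the limits.*

Inject each non-empty $\mathcal B_q$ into $\kappa_q$. Well-order $\mathcal B$ first by the resulting ordinal and then by $q$. There are only countably many $q$, so each $s\in\mathcal B_q$ has fewer than $\kappa_q$ predecessors.

We choose elements $e_s$ recursively. Let $G_s$ be generated by all terms of the sequences $b^{s'}$ with $s'\le s$ and by all $e_{s'}$ with $s'<s$. If $s\in\mathcal B_q$, then $|G_s|<\kappa_q$. By (∗), choose $e_s$ of order $q$ with $\langle e_s\rangle\cap G_s=0$. Put $G_s^+=G_s\oplus\langle e_s\rangle$.

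Call a character $\phi$ of $G$ *coherent* if, for all $s\in\mathcal B$,
$$\phi(e_s)=\lim_{p_s}\phi(b^s).\tag{4.1}$$

*Step 3: every countable subset of $G$ lies in a countably infinite subgroup $H$ such that every positive $O\subseteq\widehat H$ contains the restriction of a coherent character.*

The sets $G_s^+\setminus G_s$ are pairwise disjoint. So for countable $H$ the set
$$\mathcal B(H)=\{s:H\cap(G_s^+\setminus G_s)\ne\emptyset\}$$
is countable. Closing off in $\omega$ steps, we find a countably infinite subgroup $H$ that contains the given subset, and contains $e_s$ and all terms of $b^s$ for every $s\in\mathcal B(H)$.

Apply flexibility to the groups $\langle b:(t,b)\in\mathcal B(H)\rangle$ and the homomorphisms determined by $b\mapsto e_{(t,b)}$. We obtain $\phi\in O$ satisfying (4.1) for all $s\in\mathcal B(H)$.

Extend $\phi$ by recursion along $\mathcal B$. At stage $s$, first extend it to $H+G_s$, using divisibility of $\mathbb T$. If $s\in\mathcal B(H)$, then (4.1) already holds.

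If $s\notin\mathcal B(H)$, then $\langle e_s\rangle\cap(H+G_s)=0$. Indeed, an equation $0\ne me_s=h+g$ with $h\in H$ and $g\in G_s$ would put $h$ in $G_s^+\setminus G_s$. So we may define $\phi(e_s)$ by (4.1). When $e_s$ has finite order $q$, the right side of (4.1) is a $q$-th root of unity, because $qb^s=0$.

After the recursion, extend $\phi$ to all of $G$. It is coherent.

*Step 4: the topology.*

Give $G$ the coarsest topology making all coherent characters continuous. By (4.1), each $b^s$ has $p_s$-limit $e_s$. Hence every member of $M_t$ has a $p_t$-limit.

If $g\ne0$, apply Step 3 with $g\in H$ and the non-empty open set $O=\{\theta:\theta(g)\ne1\}$. This shows that the topology is Hausdorff.

If $u$ is an injective sequence, Step 3 and (3.1) give a coherent $\phi$ with $\mathbf m(\phi(u))=0$. A convergent sequence in $\mathbb T$ has mean of modulus $1$, so $u$ does not converge. Thus every convergent sequence is eventually constant. ∎

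*Proof of Theorem A.* Let $T=\mathcal S(G)$. By (A1) and (A2), every infinite $\kappa_q(G)$ is at least $\mathfrak c$. Apply Proposition 4.1 to the groups in $\mathcal S(G)$ and a flexible family $(p_M)_{M\in T}$ from Lemma 3.3.

Given a sequence in a finite power of $G$, Theorem 2.1 provides a subsequence whose coordinate sequences all lie in one group $C(G)+M$. This subsequence has a $p_M$-limit, which is a cluster point of the original sequence. So the topology is good. ∎

## 5. Proof of Theorem B

Let $G$ be any topological group. For $H\le G$ define
$$H^\sharp=\bigcup\Big\{\overline{H\cap\overline S}:\ S\text{ a countable subgroup of }G\Big\}.$$
The union is directed, so $H^\sharp$ is a subgroup.

Each $\overline S$ is separable and regular. It therefore has weight at most $\mathfrak c$ and size at most $2^{\mathfrak c}$. So each group in the union has size at most $2^{\mathfrak c}$ and is the closure of a subset of $H$ of size at most $\mathfrak c$. Consequently
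$$|H^\sharp|\le|H|^{\mathfrak c}\cdot2^{\mathfrak c}.\tag{5.1}$$

*Proof of (1).* Suppose $G$ is countably compact of size $\kappa$. Note that $\kappa>2^{\mathfrak c}$. Write $G=\bigcup_{n<\omega}H_n$ with subgroups $H_n$ of size less than $\kappa$. By (5.1), each $H_n^\sharp$ has size less than $\kappa$, and so has infinite index.

Choose a countable subgroup $S$ that meets infinitely many left cosets of each $H_n^\sharp$. The countably compact group $\overline S$ is then the union of the closed subgroups $\overline{H_n\cap\overline S}$, all of infinite index. This contradicts the Baire property. ∎

For (2) and (3), choose a free subgroup $F\le G$ with $G/F$ torsion. Then $|F|=r(G)\ge\mathfrak c$.

*Proof of (2).* For each countable $S\le G$, the quotient $\overline S/\overline{F\cap\overline S}$ is countably compact and torsion, hence bounded. So every countable subgroup of $G/F^\sharp$ is bounded. It follows that $G/F^\sharp$ is bounded, that is, $nG\subseteq F^\sharp$ for some $n\ge1$. Now apply (5.1). ∎

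*Proof of (3).* Put $\kappa=r(G)$ and $\mu=\operatorname{cf}\kappa$. Write $F=\bigcup_{i<\mu}F_i$ with subgroups $F_i$ of size less than $\kappa$. Since $|\overline{F_i}|\le2^{2^{|F_i|}}<\kappa$, the set $A=\bigcup_i\overline{F_i}$ has size $\kappa$.

Always $|G|_d\ge r(G)$. Suppose that $|nG|>\kappa$ for all $n\ge1$. We construct decreasing closed cosets $x_n+N_n$, where $N_n$ has index at most $2^\mu<\kappa$, such that
$$n(x_n+N_n)\cap F=\emptyset\qquad(n\ge1).$$

Start with $x_0=0$ and $N_0=G$. At stage $n$, the bound on the index gives $|nN_{n-1}|>\kappa$. So there is $x_n\in x_{n-1}+N_{n-1}$ with $nx_n\notin A$. Each $G/\overline{F_i}$ is precompact, so there is a continuous character $\chi_i$ of $G$ that is trivial on $F_i$ and has $\chi_i(nx_n)\ne1$. The group $N_n=N_{n-1}\cap\bigcap_{i<\mu}\ker\chi_i$ is as required.

By countable compactness the cosets have a common point. No positive multiple of this point lies in $F$, although $G/F$ is torsion. This is a contradiction. ∎

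## 6. The remaining case of the classification

We use the following principle.

**(W)** There are maps $j_\zeta:\omega_2\to\omega$ and countable sets $W_\zeta$ of injections $\omega\to\omega$, for $\zeta<\omega_1$, such that every injection $a:\omega\to\omega_2$ satisfies $j_\zeta\circ a\in W_\zeta$ for all but countably many $\zeta$.

It follows from CH and Silver's principle, both of which hold in $L$; see [13, 14]. Silver's principle provides a tree of height $\omega_1$ with countable levels and distinct cofinal branches $x_i$, $i<\omega_2$. It also provides countable families $\mathcal W_\zeta$ of subsets of level $\zeta$ such that, for each countably infinite $J\subseteq\omega_2$, we have $\{x_i(\zeta):i\in J\}\in\mathcal W_\zeta$ for all large $\zeta$.

To deduce (W), number each level by natural numbers and let $j_\zeta(i)$ be the number of $x_i(\zeta)$. By CH, list the $\omega$-sequences of nodes in type $\omega_1$. Given $a$, fix a level $\zeta_0$ at which the branches $x_{a(k)}$ are pairwise distinct. For large $\zeta$, the map $j_\zeta\circ a$ is injective. It is determined by a member of $\mathcal W_\zeta$ together with the sequence $(x_{a(k)}(\zeta_0))_k$, which is among the first $\zeta$ sequences listed. Let $W_\zeta$ be the countable set of injections determined in this way.

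The next proof combines Sections 2–4 with the idea of finally dense sets, which is due to Hajnal and Juhász and is used in [7].

**Proposition 6.1.** *Assume CH and (W). If $G$ satisfies (A1), $r(G)\ge\omega_1$ and $|G|_d\le\omega_2$, then $G$ admits a good topology.*

*Proof.* *Step 1: splitting off a bounded summand.*

Choose $n$ with $|nG|\le\omega_2$. Choose a pure subgroup $G_2$ of size at most $\omega_2$ that contains $nG$ and uncountably many elements of each infinite $mG[k]$, together with preimages in $G[k]$. The quotient $G/G_2$ is bounded, hence a direct sum of cyclic groups. A pure subgroup with such a quotient is a direct summand [11, §28].

Thus $G=G_1\oplus G_2$, where $G_1$ is a finite direct sum of groups $\mathbb Z(q)^{(\lambda_q)}$. Move the summands with $\lambda_q\le\omega_2$ into $G_2$. Now each non-zero $mG_1[k]$ has size greater than $\omega_2$, and hence the same size as $mG[k]$. So $G_1$ satisfies (A1) and (A2).

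Let $Q=\{q:\kappa_q(G_2)\text{ is infinite}\}$. Then $\infty\in Q$, and $\kappa_q(G_2)\ge\omega_1$ for all $q\in Q$.

Let $T$ be the set of pairs $(M,N)$, where $M\in\mathcal S(G_1)$ and $N\le G_2^\omega$ is finitely generated and spread. By CH, $|T|\le\omega_2$. We shall construct a flexible family $(p_t)_{t\in T}$ and a group topology on $G_2$ without non-trivial convergent sequences, such that each member of $N$ has a $p_{(M,N)}$-limit.

*Step 2: applying Lemma 3.2.*

Embed $G_2$ in $D=R^{(\omega_2)}$ and put $H=R^{(\omega)}$. A map $j$ between index sets induces a homomorphism $j_*$ between direct sums of copies of $R$, which sends the $i$-th copy identically onto the $j(i)$-th copy.

Split $\omega_1$ into uncountable sets $\Omega_1$ and $\Omega_2$. On $\Omega_1$, list the tasks for $T$ as in Lemma 3.3.

Fix a countable base $\mathcal O$ of non-empty open sets in $\widehat H$, and a bijection $\xi\mapsto(\zeta(\xi),O_\xi)$ from $\Omega_2$ onto $\omega_1\times\mathcal O$. List the finitely generated spread subgroups of $H^\omega$ as $N_\eta$, $\eta<\omega_1$. For $\xi\in\Omega_2$ put
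$$H_\xi=H,\qquad\pi_\xi=(j_{\zeta(\xi)})_*,\qquad\mathcal M_\xi=\{w_*N_\eta:\eta\le\xi,\ w\in W_{\zeta(\xi)}\}.$$
Apply Lemma 3.2 to all these data, obtaining $\theta_\xi$, $\Phi_\beta$ and $y_\beta$.

Every finitely generated spread $N\le D^\omega$ equals $a_*N_\eta$ for some $\eta$ and some injection $a:\omega\to\omega_2$. So (W) gives:

**(i)** For all large $\xi\in\Omega_2$, the map $\pi_\xi$ carries $N$ isomorphically onto a member of $\mathcal M_\xi$.

*Step 3: the topology on $G_2$.*

Write $\mathbb T[q]$ for the group of $q$-th roots of unity, and put $\mathbb T[\infty]=\mathbb T$. By CH, choose $q_\eta\in Q$ and $v_\eta:\Omega_2\cap\eta\to\mathbb T[q_\eta]$, for $\eta<\omega_1$, with the following property. For all $q\in Q$ and $\beta<\omega_1$, every map $\Omega_2\cap\beta\to\mathbb T[q]$ is extended by some $v_\eta$ with $q_\eta=q$.

By (∗), choose independent elements $e_\eta\in G_2$ of order $q_\eta$. Taking divisible hulls, write $D=D'\oplus\bigoplus_{\eta<\omega_1}D_\eta$ with $e_\eta\in D_\eta$.

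For $\xi\in\Omega_2$ define a character $\phi_\xi$ of $D$ as follows. On $D'\oplus\bigoplus_{\eta\le\xi}D_\eta$ it equals $\theta_\xi\pi_\xi$. On each $D_\eta$ with $\eta>\xi$ it is any character with $\phi_\xi(e_\eta)=v_\eta(\xi)$. Then:

**(ii)** On any countable subset of $D$, we have $\phi_\xi=\theta_\xi\pi_\xi$ for all large $\xi\in\Omega_2$.

**(iii)** For $q\in Q$, $\beta<\omega_1$ and $v:\Omega_2\cap\beta\to\mathbb T[q]$, some $e\in G_2$ of order $q$ has $\phi_\xi(e)=v(\xi)$ for all $\xi\in\Omega_2\cap\beta$.

Give $G_2$ the topology induced by the characters $\phi_\xi$.

Let $g\ne0$. By (W) and (ii), there is $\zeta$ such that $(j_\zeta)_*g\ne0$ and $\phi_\xi(g)=\theta_\xi((j_\zeta)_*g)$ whenever $\zeta(\xi)=\zeta$. The characters $\theta_\xi$ with $\zeta(\xi)=\zeta$ are dense in $\widehat H$, so some $\phi_\xi(g)\ne1$. Thus the topology is Hausdorff.

By Theorem 2.1, each injective sequence in $G_2$ has a subsequence that is the sum of an eventually constant sequence and a non-zero member $u$ of a cyclic spread group. By (i), (ii) and Lemma 3.2, $\mathbf m(\phi_\xi(u))=0$ for large $\xi\in\Omega_2$. So the sequence does not converge.

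*Step 4: the ultrafilters.*

Fix $t=(M,N)\in T$. Choose $\beta_0$ beyond which (i) holds for $N$ and (ii) holds for all terms of members of $N$. Choose $\beta\ge\beta_0$ such that $\Phi_\beta$ contains the countably many functions $\phi_\xi(u)$ with $\xi\in\Omega_2\cap\beta_0$ and $u\in N$. By (i), (ii) and the definition of $\Phi_\beta$, it then contains $\phi_\xi(u)$ for all $\xi\in\Omega_2\cap\beta$ and $u\in N$.

Choose a basis of $N$ consisting of elements of infinite or prime power order. These orders lie in $Q$: if $b$ has order $\ell^k$, then $\ell^{k-1}b$ takes infinitely many values. Applying (iii) to each basis element gives a homomorphism $\tau:N\to G_2$ with
$$\phi_\xi(\tau u)=y_\beta(\phi_\xi(u))\qquad(u\in N,\ \xi\in\Omega_2\cap\beta).$$

Now take $p_t$ from Lemma 3.2, with the following choices for $\xi\ge\beta$. If $\xi\in\Omega_1$, make the choice prescribed by (3.3). If $\xi\in\Omega_2$, take $M_\xi=\pi_\xi N$ and $\psi_\xi(\pi_\xi u)=\phi_\xi(\tau u)$.

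Then $\lim_{p_t}\phi_\xi(u)=\phi_\xi(\tau u)$ for all $\xi\in\Omega_2$ and $u\in N$. So $u$ has $p_t$-limit $\tau u$. The family $(p_t)_{t\in T}$ is flexible by the proof of Lemma 3.3.

*Step 5: conclusion.*

Apply Proposition 4.1 to $G_1$, assigning the group $M$ to the index $(M,N)$. Give $G=G_1\oplus G_2$ the product topology. It has no non-trivial convergent sequences.

Given finitely many sequences in $G$, apply Theorem 2.1 first to their $G_2$-components and then to their $G_1$-components. A spread group remains spread on passing to a subsequence. So along a common subsequence the components lie in $C(G_1)+M$ and $C(G_2)+N$ respectively, for some $(M,N)\in T$. All of them have $p_{(M,N)}$-limits. Hence every finite power of $G$ is countably compact. ∎

## 7. Proofs of Theorem C and Corollary D

*Proof of Theorem C.* Under GCH, an infinite cardinal $\kappa$ satisfies $\kappa^\omega=\kappa$ exactly when $\operatorname{cf}\kappa>\omega$. So (c)$\Rightarrow$(b) follows from Theorem A in the first two cases and from Proposition 6.1 in the third. The implication (b)$\Rightarrow$(a) is trivial.

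Suppose $G$ is countably compact. Then so are all the groups $mG[n]$ and $nG$. Their cardinalities are therefore finite or of uncountable cofinality. If $G$ is unbounded, then $\aleph_1\le r(G)\le|G|_d$, and there are three cases.

- If $r(G)=\aleph_1$, Theorem B(2) gives $|G|_d\le\aleph_2$.
- If $r(G)>\aleph_1$ is regular, then $r(G)^{\mathfrak c}=r(G)$, and Theorem B(2) gives $|G|_d=r(G)$.
- If $r(G)$ is singular, it is a strong limit, and Theorem B(3) gives $|G|_d=r(G)$.

In each case (c) holds. ∎

*Proof of Corollary D.* (1) Necessity follows from the standard facts in Section 1, since each $mG[n]$ is countably compact. Sufficiency is Theorem A.

(2) Apply Theorem A. An uncountable torsion-free group satisfies $r(G)=|G|_d=|G|$.

(3) Let $\kappa\ge2^{\mathfrak c}$. Under SCH, if $\operatorname{cf}\kappa>\omega$, then $\kappa^\omega=\kappa$, and (2) applies. If $\operatorname{cf}\kappa=\omega$, then $\kappa>2^{\mathfrak c}$, and SCH gives $\lambda^{\mathfrak c}\le\max(\lambda^+,2^{\mathfrak c})<\kappa$ for all $\lambda<\kappa$. So Theorem B(1) applies.

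(4) Assume GCH, and let $G$ be infinite and pseudocompact. Each $nG$ is pseudocompact, so each infinite cardinal $|nG|$ equals its $\omega$-th power. If $G$ is torsion-free, apply (2).

If $G$ is torsion, it is bounded, and so has finitely many primary components $G_\ell$. A non-zero group $\ell^aG_\ell[\ell^b]$ lies between $\ell^aG_\ell$ and the socle of $\ell^aG_\ell$. If infinite, it therefore has the same size as $\ell^aG_\ell$, which has the form $nG$. Hence (A1) holds, and Theorem A applies.

For the consistency of the negation, take a model with $2^{\mathfrak c}=\aleph_2$ and $2^{\aleph_2}>\aleph_\omega$. One is obtained by adding $\aleph_{\omega+1}$ Cohen subsets of $\omega_2$ to a model of GCH. In it, $\sigma=\aleph_2$ satisfies $\sigma^\omega=\sigma\le\aleph_\omega\le2^\sigma$. By [9, §3], both $\mathbb Z^{(\aleph_\omega)}$ and $\mathbb Z(2)^{(\aleph_\omega)}$ admit pseudocompact group topologies, and even selectively sequentially pseudocompact ones.

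On the other hand, Hausdorff's formula gives $\aleph_n^{\mathfrak c}=\aleph_n\cdot2^{\mathfrak c}<\aleph_\omega$ for all $n$. By Theorem B(1), neither group admits a countably compact group topology. ∎

## References

1. M. K. Bellini, A. C. Boero, V. O. Rodrigues, A. H. Tomita, *Algebraic structure of countably compact non-torsion Abelian groups of size continuum from selective ultrafilters*, arXiv:1909.03340.
2. M. K. Bellini, K. P. Hart, V. O. Rodrigues, A. H. Tomita, *Countably compact group topologies on arbitrarily large free Abelian groups*, arXiv:2103.12917.
3. M. K. Bellini, V. O. Rodrigues, A. H. Tomita, *Forcing a classification of non-torsion Abelian groups of size at most $2^{\mathfrak c}$ with non-trivial convergent sequences*, arXiv:2006.09961.
4. I. Castro-Pereira, A. H. Tomita, *Abelian torsion groups with a countably compact group topology*, Topology Appl. 157 (2010).
5. D. Dikranjan, A. Dorantes-Aldama, D. Shakhmatov, *A complete description of the algebraic structure of pseudocompact abelian groups*, arXiv:2611.03270.
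6. D. Dikranjan, D. Shakhmatov, *Algebraic structure of pseudocompact groups*, Mem. Amer. Math. Soc. 133 (1998), no. 633.
7. D. Dikranjan, D. Shakhmatov, *Forcing hereditarily separable compact-like group topologies on Abelian groups*, Topology Appl. 151 (2005).
8. D. Dikranjan, M. Tkachenko, *Algebraic structure of small countably compact Abelian groups*, Forum Math. 15 (2003).
9. A. Dorantes-Aldama, D. Shakhmatov, *Selectively sequentially pseudocompact group topologies on torsion and torsion-free Abelian groups*, arXiv:1708.06587.
10. E. K. van Douwen, *The weight of a pseudocompact (homogeneous) space whose cardinality has countable cofinality*, Proc. Amer. Math. Soc. 80 (1980).
11. L. Fuchs, *Infinite Abelian Groups*, Vol. I, Academic Press, 1970.
12. M. Hrušák, J. van Mill, U. A. Ramos-García, S. Shelah, *Countably compact groups without non-trivial convergent sequences*, Trans. Amer. Math. Soc. 374 (2021).
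13. I. Juhász, *Consistency results in topology*, in: Handbook of Mathematical Logic, North-Holland, 1977.
14. A. Kanamori, *On Silver's and related principles*, in: Logic Colloquium '80, North-Holland, 1982.
15. J. Mycielski, *Algebraic independence and measure*, Fund. Math. 61 (1967).
16. M. G. Tkachenko, *Countably compact and pseudocompact topologies on free Abelian groups*, Soviet Math. (Iz. VUZ) 34 (1990).
17. A. H. Tomita, *Two countably compact topological groups: one of size $\aleph_\omega$ and the other of weight $\aleph_\omega$ without non-trivial convergent sequences*, Proc. Amer. Math. Soc. 131 (2003), 2617–2622.
18. J. Trianon Fraga, V. O. Rodrigues, *The Wallace problem and countably compact torsion-free Abelian groups in ZFC*, arXiv:2608.17317.
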